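\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs,float}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\floatstyle{boxed}
\newfloat{Problem}{H}{prb}
\newfloat{Protocol}{H}{prt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ZN}{\mathbb{Z}_N}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vS}{\vec S}
\newcommand{\vA}{\vec A}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Patrascu}{P\u{a}tra\c{s}cu}

\title{Unconditional Lower Bounds for\\ Dynamic Approximate Distances}
\author{Claude}
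\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a fully dynamic distance oracle with stretch $\alpha\ge2$ on unweighted undirected $n$-vertex graphs needs query time
\[
t_q=\Omega\left(\left(\frac{\log n}{\log\alpha\cdot\log(t_uw)}\right)^2\right)
\]
in the cell-probe model with update time $t_u$ and word size $w$. Both times may be amortized, and each query may err with probability $1/3$ against an oblivious adversary. With logarithmic words, this gives $\Omega((\log n/\log\log n)^2)$ time per operation for every constant stretch, $\Omega(\log^2n/(\log\log n)^4)$ for every polylogarithmic stretch, and a super-logarithmic bound up to stretch $2^{o(\sqrt{\log n}/\log\log n)}$. Super-logarithmic bounds were previously known only for stretch below $3$.

It follows that even very coarse distance estimates are harder to maintain than connectivity. It also follows that no oracle combines polylogarithmic stretch and update time with query time $O(\log^{2-\varepsilon}n)$.

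The proof stacks $\Theta(\log\alpha)$ sparse set-intersection instances so that distances double from each level to the next. We then plant a short path, one level at a time, and use verified cell sampling to show that a fast query does not notice.
\end{abstract}

\section{Introduction}\label{sec:intro}

Approximation is the main tool for making distance queries fast. A static graph has an oracle of near-linear size that estimates every distance within a factor $O(\log n)$ in constant time~\cite{TZ05,MN07}. Under edge insertions, polylogarithmic stretch is possible with polylogarithmic amortized update time and $O(\log\log n)$ query time~\cite{FNP23}. If edges may also be deleted, an oracle of any finite stretch solves dynamic connectivity, and so needs $\Omega(\log n)$ time per operation~\cite{PD06}. Connectivity itself takes only $O(\log n(\log\log n)^2)$ time~\cite{HHKPT23}.

It has remained open whether approximate distances are any harder than this. No unconditional result excluded a fully dynamic oracle with stretch $100$ and $O(\log n)$ time per operation. We show that they are harder. For every stretch $\alpha\ge2$ and word size $\Theta(\log n)$, the update time $t_u$ and query time $t_q$ satisfy
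\[
\max(t_u,t_q)=\Omega\left(\left(\frac{\log n}{\log\alpha\cdot\log\log n}\right)^2\right).
\]
For constant $\alpha$, this equals the best bound known for \emph{exact} distances~\cite{Ko26b}. It remains $\log^{2-o(1)}n$ for all $\alpha\le2^{(\log n)^{o(1)}}$, far beyond the stretch at which the static problem becomes easy.

\paragraph{The obstacle at logarithmic stretch.}
Earlier hardness results for large stretch use graphs with few short cycles~\cite{SVY09,ABKZ22,ABF23,JX23}. They separate a short path from its shortest detour. A graph of average degree at least $3$ has a cycle of length $O(\log n)$, and these bounds become trivial as the stretch approaches $\log n$. In view of the static and incremental oracles above, a lower bound for larger stretch has to exploit the history of the graph. Our construction does so by gaining a factor of two in the stretch at each of many time scales.

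\subsection{Previous work}

\subsubsection{Dynamic distance oracles}
Forster, Goranci and Henzinger~\cite{FGH21} gave a fully dynamic oracle with stretch and update time $n^{o(1)}$. Deterministic oracles in this regime are due to Chuzhoy and Zhang~\cite{CZ23} and to Kyng, Meierhans and Probst Gutenberg~\cite{KMP24}. The latter has worst-case update time and answers queries on unweighted graphs in $O(\log n)$ time. With update time $n^\varepsilon$, the stretch can be a constant that grows at least exponentially in $1/\varepsilon$~\cite{FGNS23,HLS24}. These algorithms maintain hierarchies in which the losses of the levels multiply. Our hard instance also has multiplying losses, but the lower bound assumes nothing about how the oracle is organized.

\subsubsection{Conditional lower bounds}
The multiphase and online matrix-vector conjectures give polynomial lower bounds for small constant stretch~\cite{Pat10,HKNS15}. Abboud, Bringmann, Khoury and Zamir~\cite{ABKZ22} reached every constant stretch $\alpha$, with a bound of $m^{\Omega(1/\alpha)}$ per operation on $m$-edge graphs. The exponent was improved in~\cite{ABF23,JX23}. These three papers assume the 3SUM or APSP hypothesis, and both hypotheses have since been refuted~\cite{AW26}.

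\subsubsection{Unconditional cell-probe lower bounds}
Sommer, Verbin and Yu~\cite{SVY09} showed that a static oracle for sparse graphs needs space roughly $n^{1+\Omega(1/(\alpha t_q))}$. For dynamic problems, Larsen~\cite{Lar12} combined the Chronogram method~\cite{FS89} with cell sampling~\cite{PTW10} to obtain $\Omega((\log n/\log\log n)^2)$ for weighted range counting. Bounds of $\widetilde\Omega(\log^{3/2}n)$ followed for Boolean problems~\cite{LWY20} and for directed reachability~\cite{LY25}. Ko attained Larsen's bound for multiphase Inner Product~\cite{Ko26a}, for multiphase Disjointness~\cite{Ko26b}, for Disjointness with amortization and small constant error~\cite{Ko26c}, and for range parity~\cite{Ko26d}.

The result closest to ours is in~\cite{Ko26b}. It gives $\Omega((\log n/\log\log n)^2)$ for undirected distances with stretch below $2$, and for the distance to a marked set with stretch below $3$. For stretch $3$ or more, we know of no earlier bound on $\max(t_u,t_q)$ above the $\Omega(\log n)$ inherited from connectivity.

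\subsection{Our results}

\paragraph{Main result: approximate distances.}
We study the following problem.

\begin{Problem}
\begin{itemize}[leftmargin=*]
\item \emph{Preprocessing.} An unweighted undirected graph on $n$ vertices is given.
\item \emph{Update.} One edge is inserted or deleted.
\item \emph{Query.} Given vertices $u,v$, return $\widehat d$ with $\dist(u,v)\le\widehat d\le\alpha\cdot\dist(u,v)$.
\end{itemize}
\caption{Fully dynamic distance oracle with stretch $\alpha$\label{prob:oracle}}
\end{Problem}

\begin{theorem}[Main theorem, informal]\label{thm:informal}
Let $\alpha\ge2$ and $w\ge\log n$. A cell-probe data structure for Problem~\ref{prob:oracle} with word size $w$, expected amortized update and query times $t_u$ and $t_q$, and error probability at most $1/3$ per query has
\[
t_q=\Omega\left(\left(\frac{\log n}{\log\alpha\cdot\log(t_uw)}\right)^2\right).
\]
This holds even if the graph always has at most $n$ edges and one endpoint of the queries is fixed.
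\end{theorem}

\noindent The model is defined in Section~\ref{sec:model}, and the precise statement is Theorem~\ref{thm:main}. In the two corollaries below, $w=\Theta(\log n)$.

\paragraph{Corollary I: distances versus connectivity.}
Either $t_u\ge\log^2n$ or $\log(t_uw)=O(\log\log n)$. This gives the following bound, illustrated in Table~\ref{tab:bounds}.

\begin{corollary}\label{cor:max}
Every fully dynamic oracle with stretch $\alpha\ge2$ has $\max(t_u,t_q)=\Omega\big((\log n/(\log\alpha\cdot\log\log n))^2\big)$.
\end{corollary}

\begin{table}[H]
\centering
\begin{tabular}{@{}lll@{}}
\toprule
Stretch & Previous bound~\cite{PD06} & This paper\\
\midrule
any constant $\alpha\ge3$ & $\Omega(\log n)$ & $\Omega(\log^2n/(\log\log n)^2)$\\
$(\log n)^{O(1)}$ & $\Omega(\log n)$ & $\Omega(\log^2n/(\log\log n)^4)$\\
$2^{(\log n)^\delta}$, $0<\delta<1/2$ & $\Omega(\log n)$ & $\Omega(\log^{2-2\delta}n/(\log\log n)^2)$\\
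\bottomrule
\end{tabular}
\caption{Unconditional lower bounds on $\max(t_u,t_q)$.}\label{tab:bounds}
\end{table}

\paragraph{Corollary II: the price of fast queries.}
Solving the trade-off for $\log\alpha\cdot\log(t_uw)$ gives a bound that is larger than any polylogarithm.

\begin{corollary}\label{cor:fast}
Fix $\varepsilon>0$. A fully dynamic oracle with $t_q=O(\log^{2-\varepsilon}n)$ has $\max(\alpha,t_u)\ge2^{\Omega(\log^{\varepsilon/4}n)}$. If the stretch is polylogarithmic and $t_q=O(\log n)$, then $t_u\ge2^{\Omega(\sqrt{\log n}/\log\log n)}$.
\end{corollary}

Thus the two $n^{o(1)}$ factors in the oracle of~\cite{KMP24} cannot both become polylogarithmic at its query time. Theorem~\ref{thm:informal} also holds for insert-only oracles with worst-case update time, so the guarantees of~\cite{FNP23} cannot be deamortized. Appendix~\ref{sec:reductions} proves this and gives further consequences.

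We do not claim that the trade-off is tight. Whether stretch, update time and query time can all be polylogarithmic, with larger exponents, remains open. A negative answer would go well beyond the known dynamic cell-probe lower bounds; see the discussion in~\cite{Ko26a}.

\subsection{Proof overview}

We show that it is hard to distinguish distance at most $g+1$ from distance more than $2^g$. An outer layer builds the graph and a sequence of $g+1$ distributions that leads from the far case to the near case. An inner layer shows that a fast query behaves almost identically on consecutive distributions.

\subsubsection{The outer layer: doubling the distance}
The graph has layers $V_0,\dots,V_g$ and a target $t$. Each layer is divided into clusters, and the clusters form a tree. Every cluster has a list of random \emph{ports} in its parent cluster. The vertices of $V_0$ are singleton clusters and are joined to all their ports. In higher layers, an update \emph{activates} a vertex by joining it to one port of its cluster. We never let a cluster have two active ports. A path between two active vertices of a layer must therefore descend from that layer at least twice, and by induction its length is exponential in the height.

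A random vertex $q\in V_0$ is far from $t$. It is near $t$ if one of its ports is active, the port to which that vertex is joined is also active, and so on up to the top. Each of these $g$ coincidences is an intersection between a list of ports and a set of activated vertices. We activate the layers from the bottom up, using $\kappa=\Theta(\log n/(g\log(t_uw)))$ epochs of geometrically decreasing size for each layer. If $t_q$ is much smaller than $\kappa^2$, then each layer has an epoch from which the query typically reads at most $\kappa$ cells. We plant the coincidences in these epochs, starting at the top.

\subsubsection{The inner layer: a weighted simulation}
To plant one coincidence, we use Ko's 2.5-round game~\cite{Ko26a}. Alice simulates the query from a sample of the cells written in the epoch, and Bob checks her simulation. The direct-sum analysis of~\cite{KW20,Ko26a} shows that a random port stays almost uniform, and almost independent of what Bob knows. As in the corruption argument of~\cite{Ko26b}, which builds on~\cite{BFS86}, we then need only a lower bound on the probability of an intersection.

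Since we take $g$ steps, each may lose only $O(1/g)$ in probability, although a simulation may succeed with a far smaller probability than that. We weight a successful simulation by the inverse of its success probability, which makes it an unbiased estimate of the real execution. Related devices appear in~\cite{Ko26c}, where acceptance probabilities are equalized, and in the signed estimator of~\cite{Ko26d}.

\subsubsection{From one level to many}
The main difficulty is that planting the upper levels is a very rare event. It confines the query to a tiny fraction of the clusters of the current level, and the later updates determine which ones. There are then too few relevant queries for a direct-sum argument.

We avoid conditioning on this event. Instead we plant a coincidence by \emph{cyclically shifting} all the vertices proposed for activation in one epoch. Every query can then be planted by a suitable shift vector. Bob sends the later writes for \emph{all} shift vectors at once, so his message does not depend on the query. Each further level multiplies the number of shift vectors by the cluster size $N$, but divides the number of updates by the branching factor $Q$ of the cluster tree. We take $Q\gg N$, and the message stays short.

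\subsubsection{The complete argument}
\begin{enumerate}[leftmargin=*]
\item \textbf{Hybrids} (Section~\ref{sec:dist}). Let $\pi_j$ be the probability of a cheap execution that answers ``far'' when the levels above $j$ are planted.
\item \textbf{Simulation} (Section~\ref{sec:sim}). Both $\pi_j$ and $\pi_{j-1}$ are expressed through the weight output by a single protocol.
\item \textbf{One step} (Section~\ref{sec:comm}). Three information bounds give $\pi_{j-1}\ge\pi_j-0.11/g$.
\item \textbf{The gap} (Section~\ref{sec:gap}). The geometry of the graph forces $\pi_g>0.62$ and $\pi_0<0.35$, a contradiction.
\end{enumerate}

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes the model and notation. Section~\ref{sec:main} contains the main proof, apart from the distance estimates, which are in Section~\ref{sec:gap}. Reductions are in Appendix~\ref{sec:reductions}.

\section{Preliminaries}\label{sec:prelim}

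\subsection{Cell-probe conventions}\label{sec:model}
The memory has $2^w$ cells of $w$ bits, where $w\ge\log n\ge2$. Nothing else is retained between operations. A probe reads a cell and may overwrite it. The data structure has free access to a read-only random tape, and for a fixed tape each operation is a decision tree of probes. The initial graph is preprocessed for free.

We say that the amortized times are $t_u$ and $t_q$ if, for every initial graph, every fixed sequence of $k_u$ updates and $k_q$ queries takes at most $k_ut_u+k_qt_q+C_0$ probes in expectation. Here $C_0$ may be any finite function of $n$. This term also covers data structures that start from the empty graph and pay for inserting the initial edges. In every fixed sequence, each query must be correct with probability at least $2/3$. We assume that $t_q\ge1$ and that $t_u$ is a positive integer.

\subsection{Information theory}
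We write $H$ for entropy and $I$ for mutual information, in bits. For distributions $\mu,\nu$ on a finite set, let
\[
h(\mu,\nu):=\Big(\sum_v\big(\sqrt{\mu(v)}-\sqrt{\nu(v)}\big)^2\Big)^{1/2}.
\]
We use the chain rule, data processing, and the following standard facts~\cite{CT06}.

\begin{fact}\label{fact:info}
Let all random variables below have finite range.
\begin{enumerate}[label=(\alph*)]
\item If $A'$ is a function of $(A,C)$, then $I(A;B\mid C,A')\le I(A;B\mid C)$.
\item If $A_1,\dots,A_k$ are independent given $C$, then $\sum_iI(A_i;B\mid C)\le I(A_1,\dots,A_k;B\mid C)$.
\item If $\mu_C$ and $\mu_{B,C}$ are the laws of $A$ given $C$ and given $(B,C)$, then $\E\,h(\mu_{B,C},\mu_C)\le\sqrt{I(A;B\mid C)}$.
\item If $0\le f\le1$, and $A'$ has the law of $A$ and is independent of $B$, then $\E f(A,B)\le\E f(A',B)+\sqrt{I(A;B)}$.
\end{enumerate}
\end{fact}

\noindent Parts (a) and (b) follow from the chain rule. Part (c) combines Jensen's inequality with the fact that $h^2$ is at most the KL divergence. Part (d) follows from Pinsker's inequality.

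A \emph{list} is a set of addresses, each with a $w$-bit content, or the symbol $\bot$, which has no entries. We write $\dom U$ for the addresses of a list $U$, and $U|_R$ for its restriction to an address set $R$, with $\bot|_R=\bot$.

\begin{fact}\label{fact:list}
A random list with at most $k$ entries in expectation, where $k\ge1$, has entropy at most $4wk$.
\end{fact}
\begin{proof}
Use a flag for $\bot$, a continuation bit and $2w$ bits per entry, and a stop bit. This prefix-free code has expected length at most $2+(2w+1)k\le4wk$.
\end{proof}

\section{Main proof}\label{sec:main}

In the \emph{$g$-gap problem}, the graph has a fixed target $t$, and a query names a vertex $q$. The answer must be ``near'' if $\dist(q,t)\le g+1$ and ``far'' if $\dist(q,t)>2^g$. Otherwise both answers are correct.

\begin{theorem}[Main theorem]\label{thm:main}
There is an absolute constant $c>0$ such that, for every integer $g\ge1$, every data structure for the $g$-gap problem on $n$ vertices satisfies
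\[
t_q\ge c\left(\frac{\log n}{g\log(t_uw)}\right)^2.
\]
This holds even if the graph always has at most $n$ edges and every deletion removes the most recently inserted edge that is still present.
\end{theorem}

To deduce Theorem~\ref{thm:informal}, take $g=2\lceil\log\alpha\rceil+2$. Then $2^g\ge\alpha2^{g/2+1}\ge\alpha(g+1)$. An oracle of stretch $\alpha$ therefore solves the $g$-gap problem by answering ``far'' exactly when its estimate exceeds $2^g$.

\subsection{The hard distribution}\label{sec:dist}

Set
\begin{gather*}
\gamma:=2t_uw^4,\qquad \theta:=4w\gamma,\qquad \beta:=10^4w^2\theta,\qquad
\kappa:=\left\lfloor\frac{\log n}{23g\log\beta}\right\rfloor,\qquad L:=g\kappa,\\
\Lambda:=\beta^\kappa,\qquad D:=\Lambda^3,\qquad N:=\Lambda^{15},\qquad Q:=\Lambda^{19}.
\end{gather*}
We will derive a contradiction from the assumption
\begin{equation}\label{eq:fast}
t_q\le\kappa^2/300.
\end{equation}
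Since $t_q\ge1$, the assumption implies $\kappa\ge1$. Hence $\Lambda\ge\beta$ and $g,\kappa\le L\le\log n\le w$.

\paragraph{The graph.}
For $0\le j\le g$, the \emph{clusters} of level $j$ are the strings in $Y_j:=[Q]^{g-j}$. For $j<g$, the parent $z^+\in Y_{j+1}$ of $z\in Y_j$ is obtained by deleting the last digit. The vertex set consists of
\[
V_0:=Y_0,\qquad V_j:=Y_j\times\ZN\quad(1\le j\le g),\qquad V_{g+1}:=\{t\}.
\]
For each cluster $z$ of level $j<g$ and each $a\in[D]$, draw $S(z,a)\in\ZN$ independently and uniformly. The $a$-th \emph{port} of $z$ is
\[
P(z,a):=(z^+,S(z,a))\in V_{j+1}.
\]
Every port of the unique cluster of level $g$ is $t$. The initial graph joins each $q\in V_0$ to each of its ports, and these edges are never deleted.

Every other edge will join a vertex $(y,v)$ to a port of $y$. There are at most $2Q^g$ vertices and at most $2DQ^g\le\Lambda^{23g}\le n$ possible edges. We add isolated vertices to reach $n$ vertices.

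\paragraph{Batches.}
There are $L$ \emph{epochs}. Level $j\in[g]$ owns the epochs $e=(j-1)\kappa+1,\dots,j\kappa$. For such an epoch, let
\[
m_e:=\beta^{j\kappa-e+1}\in[\beta,\Lambda],\qquad n_e:=Q^{g-j}Dm_e.
\]
The numbers $n_1>n_2>\dots>n_L$ are powers of $\beta$. A \emph{batch} for epoch $e$ is an array $X\colon Y_j\times[D]\times[m_e]\to\ZN$, which has $n_e$ entries. The entry $(y,b,r)$ \emph{proposes} the edge from $(y,X(y,b,r))\in V_j$ to $P(y,b)$.

For $j\in[g]$, a vertex of $V_j$ is \emph{active} if it currently has an edge to $V_{j+1}$. Two vertices of $V_j$ \emph{conflict} if they are equal or are ports of the same cluster. To insert a batch, go through its entries in lexicographic order, and insert each proposed edge whose lower endpoint conflicts with no active vertex. Deleting edges cannot create a conflict, so at all times
\begin{equation}\label{eq:invariant}
\begin{gathered}
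\text{an active vertex has exactly one edge to the next layer,}\\
\text{and no two distinct active vertices conflict.}
\end{gathered}
\end{equation}

\paragraph{The operation sequence.}
Let $n_0\ge C_0$ be a positive multiple of $n_1$. The sequence is generated by calling $\mathrm{Run}(1)$, where:
\begin{itemize}[leftmargin=*]
\item For $e\le L$, $\mathrm{Run}(e)$ performs $n_{e-1}/n_e$ \emph{iterations}. An iteration inserts a fresh uniformly random batch for epoch $e$, calls $\mathrm{Run}(e+1)$, and deletes the edges of this batch in reverse order.
\item $\mathrm{Run}(L+1)$ asks $2Lt_un_L$ independent uniform queries from $V_0$.
\end{itemize}
In total, epoch $e$ has $n_0/n_e$ iterations. There are at most $2Ln_0$ updates and exactly $k_q:=2Lt_un_0$ queries. The expected number of probes is therefore at most
\begin{equation}\label{eq:total}
2Ln_0t_u+k_qt_q+C_0\le3k_qt_q.
\end{equation}

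\paragraph{The selected query.}
Choose one of the $k_q$ query positions uniformly and independently, and let $q$ be the vertex queried there. This position lies in one iteration of each epoch, which we call \emph{current}. Let $X^1,\dots,X^L$ be the current batches. Let $\omega$ consist of the random tape, the chosen position, all other batches and all other queries. Then $S,X^1,\dots,X^L,q,\omega$ are independent. From now on we stop the execution after the selected query.

\emph{Segment} $e$ runs from the start of the current iteration of epoch $e$ to the start of the current iteration of epoch $e+1$. Segment $L$ ends just before the selected query. The execution up to the end of segment $e$ is determined by $(\omega,S,X^1,\dots,X^e)$, and the execution before segment $1$ is determined by $(\omega,S)$.

The \emph{label} of a cell is the last segment that writes it, or $0$ if there is none. The \emph{log} $U_e$ is the list of cells written in segment $e$, with their contents at the end of that segment. If there are more than $\gamma n_e$ such cells, we set $U_e:=\bot$ instead.

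\begin{claim}[Cheap executions]\label{clm:cheap}
There are epochs $e_1,\dots,e_g$, with $e_j$ owned by level $j$, such that the following all hold with probability at least $0.97$:
\begin{enumerate}[label=(\roman*)]
\item no log is $\bot$;
\item the selected query makes at most $\kappa^2$ probes;
\item for every $j$, the selected query probes at most $\kappa$ distinct cells with label $e_j$.
\end{enumerate}
\end{claim}
\begin{proof}
The iterations of epoch $e$ are disjoint in time, and the current one is uniform among them. By \eqref{eq:total} and \eqref{eq:fast}, segment $e$ makes at most $6Lt_ut_qn_e\le t_uw^3n_e/50$ probes in expectation. Markov's inequality gives $\Pr[U_e=\bot]\le1/(100w)$. So (i) fails with probability at most $0.01$.

The selected query makes at most $3t_q\le\kappa^2/100$ probes in expectation, so (ii) fails with probability at most $0.01$. Let $\tau_e$ be the expected number of distinct cells with label $e$ that it probes, and let $e_j$ minimize $\tau_e$ among the $\kappa$ epochs of level $j$. Then $\sum_j\tau_{e_j}\le3t_q/\kappa\le\kappa/100$. So (iii) fails with probability at most $0.01$.
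\end{proof}

Fix these epochs. Let $F$ be the event that (i)--(iii) hold and the selected query answers ``far''.

\paragraph{Hybrids.}
Let $z_j\in Y_j$ be the ancestor of $q$ at level $j$, so $z_0=q$. Draw $a_0,\dots,a_g\in[D]$ and $r_j\in[m_{e_j}]$ for $j\in[g]$, uniformly and independently of everything else. Define the \emph{shifts}
\[
c_j:=S(z_{j-1},a_{j-1})-X^{e_j}(z_j,a_j,r_j)\in\ZN.
\]
Write $X^{e_j}+c_j$ for the batch with $c_j$ added to every entry. The map $X^{e_j}\mapsto X^{e_j}+c_j$ is $N$-to-one onto the batches $X$ that satisfy
\begin{equation}\label{eq:plant}
X(z_j,a_j,r_j)=S(z_{j-1},a_{j-1}).
\end{equation}
Hence, given all the independent variables other than $X^{e_j}$, the shifted batch is uniform subject to \eqref{eq:plant}.

For $0\le j\le g$, the \emph{hybrid} $\cH_j$ is the execution in which the current batch $X^{e_i}$ is replaced by $X^{e_i}+c_i$ for every $i>j$. The insertion rule is applied to the resulting batches, so \eqref{eq:invariant} holds in every hybrid. The hybrid $\cH_g$ is the original execution. Let $\pi_j$ be the probability of $F$ in $\cH_j$.

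\begin{lemma}[Distance gap]\label{lem:gap}
At the selected query, $\dist(q,t)>2^g$ with probability at least $0.99$ in $\cH_g$, and $\dist(q,t)\le g+1$ with probability at least $0.99$ in $\cH_0$.
\end{lemma}

\noindent We prove this lemma in Section~\ref{sec:gap}.

\subsection{Simulation theorem}\label{sec:sim}

\paragraph{Setup.}
Fix $j\in[g]$, and abbreviate
\[
e:=e_j,\quad m:=m_e,\quad X:=X^e,\quad U:=U_e,\quad z:=z_{j-1},\quad a:=a_{j-1},\quad b:=a_j,\quad r:=r_j.
\]
Let $\vS$ be the restriction of $S$ to $Y_{j-1}\times[D]$. It has $J:=Q^{g-j+1}D$ entries, and
\begin{equation}\label{eq:ratio}
n_e/J=m/Q\le\Lambda^{-18}.
\end{equation}
Let $\Xi$ consist of $\omega$, the rest of $S$, the other unshifted current batches, the last $j-1$ digits of $q$, and the remaining $a_i$ and $r_i$. \emph{Until the end of the proof of Lemma~\ref{lem:step}, we condition on an arbitrary value of $\Xi$.} The variables $\vS,X,z,a,b,r$ remain independent and uniform. The event $F$ always refers to $\cH_j$. We record three dependencies.
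\begin{itemize}[leftmargin=*]
\item The execution before segment $e$ is a function of $\vS$. The log $U$ is a function of $(\vS,X)$.
\item The query $q$ and the shifts $c_{j+1},\dots,c_g$ are functions of $(z,b)$.
\item The whole execution $\cH_j$ is a function of $(\vS,X,z,b)$. It does not depend on $a$ or $r$.
\end{itemize}
Let
\[
\sigma:=S(z,a),\qquad x:=X(z^+,b,r).
\]
Condition \eqref{eq:plant} reads $\sigma=x$. It has probability $1/N$ over $X$ for every value of the other variables. The hybrid $\cH_{j-1}$ differs from $\cH_j$ only in that $X$ is shifted, so
\begin{equation}\label{eq:ratio-id}
\Pr[F\text{ holds in }\cH_{j-1}]=\E\big[\one_F\cdot N\cdot\one[\sigma=x]\big].
\end{equation}

For every vector $(c'_{j+1},\dots,c'_g)\in\ZN^{g-j}$, consider the execution with $X^{e_i}$ replaced by $X^{e_i}+c'_i$ for $i>j$. Let $\Psi$ be the table of the logs $U_{e+1},\dots,U_L$ of all these executions. It is a function of $(\vS,X)$. Finally, let $R$ be a public random set of addresses, independent of everything else, that contains each address independently with probability $1/\beta$.

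\begin{Protocol}
Alice holds $\vS$, Bob holds $X$, and Merlin holds both.
\begin{enumerate}[leftmargin=*]
\item Merlin sends $(U,\Psi)$ to Bob.
\item Bob sends $\Phi:=(U|_R,\Psi)$ to Alice.
\item Alice receives $(z,b)$ and computes $q$ and $c_{j+1},\dots,c_g$. She computes the memory, labels and logs before segment $e$. She applies $U|_R$, and then the later logs that $\Psi$ lists for these shifts, updating contents and labels in order. She runs the query $q$ on the result, stopping if it attempts more than $\kappa^2$ probes.

If her logs, labels and run violate one of (i)--(iii), or the answer is not ``far'', she sends $A_{z,b}:=\bot$. Otherwise $A_{z,b}$ is the set of probed addresses that occur in none of the later logs she applied.
\item If $A_{z,b}\ne\bot$ and $A_{z,b}\cap\dom U\subseteq R$, Bob outputs the weight $\lambda:=\beta^{|A_{z,b}\cap\dom U|}$. Otherwise he outputs $\lambda:=0$.
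\end{enumerate}
\caption{The weighted simulation for level $j$, in the 2.5-round format of~\cite{Ko26a}\label{prot:sim}}
\end{Protocol}

If $F$ holds, let $K$ be the set of cells with label $e$ that the selected query probes in $\cH_j$. Otherwise let $K:=\emptyset$. Thus $|K|\le\kappa$, and $K$ is a function of $(\vS,X,z,b)$.

\begin{theorem}[Simulation theorem]\label{thm:sim}
Protocol~\ref{prot:sim} has the following properties.
\begin{enumerate}[label=(\alph*)]
\item \emph{(Weight)} $\lambda=\one_F\cdot\one[K\subseteq R]\cdot\beta^{|K|}$. In particular, $0\le\lambda\le\Lambda$, and the average of $\lambda$ over $R$ is $\one_F$.
\item \emph{(Merlin and Bob)} $H(U,\Psi)\le2\theta n_e$ and $H(\Phi)\le4\theta n_e/\beta$.
\item \emph{(Alice)} For each fixed $(z,b)$, the message $A_{z,b}$ is a function of $(\vS,\Phi)$ and has entropy at most $\theta$.
\end{enumerate}
\end{theorem}
\begin{proof}
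(a) If some log of $\cH_j$ is $\bot$, Alice sees this, and both sides are zero. Assume that no log is $\bot$. Call an address \emph{reliable} if it occurs in a later log of $\cH_j$, or lies outside $\dom U$, or lies in $R$. At a reliable address, Alice has the true content and the true label.

Suppose that $\lambda>0$. Then every address she probes is reliable, so her run is the true run. Hence $F$ holds, and $K=A_{z,b}\cap\dom U\subseteq R$. Conversely, suppose that $F$ holds and $K\subseteq R$. An address of the true run that lies in $\dom U$ and in no later log has label $e$, so it lies in $K$. Thus every address of the true run is reliable. Alice reproduces this run, and Bob outputs $\beta^{|K|}$. The remaining assertions follow from $|K|\le\kappa$ and $\Pr_R[K\subseteq R]=\beta^{-|K|}$.

(b) By Fact~\ref{fact:list}, any one version of a log $U_{e'}$ has entropy at most $\theta n_{e'}$, and $H(U|_R)\le\theta n_e/\beta$. The later logs of level $j$ do not depend on the shift vector, and their epochs have total size at most $2n_e/\beta$. A log of level $j+i$ depends only on $c'_{j+1},\dots,c'_{j+i}$, so $\Psi$ contains at most $N^i$ versions of it. The epochs of that level have total size at most $2Q^{g-j-i}D\Lambda$. Since $N/Q=\Lambda^{-4}$,
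\[
\sum_{i\ge1}N^i\cdot2Q^{g-j-i}D\Lambda\le4Q^{g-j}D\Lambda^{-3}\le Q^{g-j}D\le n_e/\beta.
\]
By subadditivity, $H(\Psi)\le3\theta n_e/\beta$. Both bounds follow.

(c) The first assertion is immediate from the protocol. The message is $\bot$ or a set of at most $\kappa^2$ addresses, so its entropy is at most $4w\kappa^2\le\theta$.
\end{proof}

\subsection{Communication lower bound}\label{sec:comm}

We show that Bob's weight cannot avoid the event $\sigma=x$. Let $\vA:=(A_{z',b})_{z'\in Y_{j-1}}$ collect Alice's messages for all clusters, with the actual value of $b$. Order the entries of $\vS$ lexicographically, and let $\vS_<$ be the entries before position $(z,a)$. Define
\[
M:=(R,b,\Phi,\vA),\qquad Z:=(M,z,a,\vS_<),\qquad W:=(X,U).
\]
The weight $\lambda$ is a function of $(Z,W)$. Conditioning on all of Alice's messages in this way is a device of~\cite{KW20,Ko26a}.

\begin{claim}[Direct sum]\label{clm:sum}
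$I(\sigma;Z)=I(\vS;M)/J$ and $I(\sigma;W\mid Z)=I(\vS;W\mid M)/J$.
\end{claim}
\begin{proof}
The position $(z,a)$ is uniform and independent of $(\vS,M,W)$, and the entries of $\vS$ are independent and uniform. So the two left sides are the averages, over the $J$ positions, of $I(S(z,a);M\mid\vS_<)$ and $I(S(z,a);W\mid M,\vS_<)$. Apply the chain rule.
\end{proof}

\subsubsection{Information about the port}

\begin{proposition}\label{prop:port}
$I(\sigma;Z)\le2\theta\Lambda^{-3}$.
\end{proposition}
\begin{proof}
The pair $(R,b)$ is independent of $\vS$, and $\vA$ consists of $J/D$ messages. Theorem~\ref{thm:sim} gives
\[
I(\vS;M)\le H(\Phi)+H(\vA\mid b)\le4\theta n_e/\beta+\theta J/D.
\]
Divide by $J$, and use Claim~\ref{clm:sum}, \eqref{eq:ratio} and $D=\Lambda^3$.
\end{proof}

\subsubsection{Information about the update}

The weight can be as large as $\Lambda$, and here we cannot afford to lose this factor. We therefore bound the information directly under the weighted distribution. Let $\tZ$ be the value that $Z$ takes when $R$ is replaced by $R\cup K$ throughout, including in $\Phi$ and $\vA$. When all variables other than $R$ are fixed, $R\cup K$ has the law of $R$ conditioned on $K\subseteq R$. So, for every function $f$,
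\begin{equation}\label{eq:tilt}
\E f(\tZ,x)=\E\big[\one[K\subseteq R]\,\beta^{|K|}f(Z,x)\big].
\end{equation}
In particular, $\tZ$ takes values in the support of $Z$.

\begin{proposition}\label{prop:update}
$I(x;\tZ)\le5\theta/\beta$.
\end{proposition}
\begin{proof}
Let $T:=(R,\vS,z,a,b)$, which is independent of $X$. The batch $X$ consists of $n_e/m$ independent rows $X(y',b',\cdot)$. Let $B:=X(z^+,b,\cdot)$ be the row that contains $x$. Its index is uniform, and $(z,a,b)$ is independent of $(R,\vS,X,\Phi)$. By Fact~\ref{fact:info}(b),
\[
I(B;\Phi\mid T)\le\frac m{n_e}\,I(X;\Phi\mid R,\vS)\le\frac m{n_e}\,H(\Phi)\le\frac{4\theta m}\beta.
\]
The list $U|_K$ has at most $\kappa$ entries, so its entropy is at most $\theta$. Hence
\[
I(B;\Phi,U|_K\mid T)\le4\theta m/\beta+\theta.
\]
Since $K=\dom(U|_K)$, the variable $\tZ$ is a function of $(T,\Phi,U|_K)$. The index $r$ is independent of $(X,T,\Phi,U|_K)$, and $x$ is independent of $(T,r)$. Data processing and Fact~\ref{fact:info}(b), applied now to the $m$ entries of $B$, give
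\[
I(x;\tZ)\le I(x;\Phi,U|_K\mid T,r)\le\frac1m\,I(B;\Phi,U|_K\mid T)\le\frac{4\theta}\beta+\frac\theta m.
\]
Finally, $m\ge\beta$.
\end{proof}

\subsubsection{Correlation between the port and the update}

The event $\sigma=x$ has probability only $1/N$, so the correlation must be much smaller than $1/N$.

\begin{proposition}\label{prop:corr}
$N\cdot I(\sigma;W\mid Z)\le2\theta\Lambda^{-3}$.
\end{proposition}
\begin{proof}
The vector $\vA$ is a function of $(\vS,\Phi,b)$, so Fact~\ref{fact:info}(a) removes it from the conditioning. Also $\Phi$ is a function of $(R,U,\Psi)$, and $X$ is independent of $(\vS,R,b)$. Therefore
\begin{align*}
I(\vS;W\mid M)&\le I(\vS;W\mid R,b,\Phi)\le I(\vS;X,U,\Psi\mid R,b)\\
&=I(\vS;U,\Psi\mid X,R,b)\le H(U,\Psi)\le2\theta n_e.
\end{align*}
By Claim~\ref{clm:sum} and \eqref{eq:ratio}, $I(\sigma;W\mid Z)\le2\theta\Lambda^{-18}$. Multiply by $N=\Lambda^{15}$.
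\end{proof}

\subsubsection{The main contradiction}

\begin{lemma}[One hybrid step]\label{lem:step}
For every $j\in[g]$, we have $\pi_{j-1}\ge\pi_j-0.11/w$.
\end{lemma}
\begin{proof}
Let $\mu_Z$ and $\mu_{Z,W}$ be the laws of $\sigma$ given $Z$ and given $(Z,W)$. Both $\lambda$ and $x$ are functions of $(Z,W,r)$, and $r$ is independent of $(\sigma,Z,W)$. By Theorem~\ref{thm:sim}(a) and \eqref{eq:ratio-id},
\begin{equation}\label{eq:two}
\Pr[F\text{ holds in }\cH_j]=\E\lambda,\qquad
\Pr[F\text{ holds in }\cH_{j-1}]=\E\big[\lambda\cdot N\mu_{Z,W}(x)\big].
\end{equation}
For $v\in\ZN$, let
\[
\psi_Z(v):=\max\big\{0,\,1-\sqrt{N\mu_Z(v)}\big\}\in[0,1].
\]
We have $u\ge2\sqrt u-1$ for all $u\ge0$, and $\sqrt{\mu_{Z,W}(x)}\ge\sqrt{\mu_Z(x)}-h(\mu_{Z,W},\mu_Z)$. Thus
\begin{equation}\label{eq:pointwise}
N\mu_{Z,W}(x)\ge1-2\psi_Z(x)-2\sqrt N\,h(\mu_{Z,W},\mu_Z).
\end{equation}
We bound the weighted expectations of the two error terms.

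\emph{The correlation term.} By $\lambda\le\Lambda$, Fact~\ref{fact:info}(c) and Proposition~\ref{prop:corr},
\[
\E\big[\lambda\sqrt N\,h(\mu_{Z,W},\mu_Z)\big]\le\Lambda\sqrt{2\theta\Lambda^{-3}}\le\sqrt{2\theta/\beta}.
\]

\emph{The marginal term.} Let $\nu$ be uniform on $\ZN$, and let $\bar\psi_Z:=\frac1N\sum_v\psi_Z(v)$. By Cauchy--Schwarz,
\[
\bar\psi_Z\le\Big(\frac1N\sum_v\big(1-\sqrt{N\mu_Z(v)}\big)^2\Big)^{1/2}=h(\mu_Z,\nu).
\]
Since $\sigma$ is uniform, Fact~\ref{fact:info}(c) and Proposition~\ref{prop:port} give $\E\bar\psi_Z\le\sqrt{2\theta\Lambda^{-3}}$. Now
\[
\E[\lambda\psi_Z(x)]\le\E\psi_{\tZ}(x)\le\E\bar\psi_{\tZ}+\sqrt{5\theta/\beta}
\le\Lambda\,\E\bar\psi_Z+\sqrt{5\theta/\beta}\le\sqrt{2\theta/\beta}+\sqrt{5\theta/\beta}.
\]
The first inequality uses Theorem~\ref{thm:sim}(a) and \eqref{eq:tilt}. The second uses Fact~\ref{fact:info}(d), Proposition~\ref{prop:update} and the uniformity of $x$. The third uses \eqref{eq:tilt} and $\beta^{|K|}\le\Lambda$.

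Multiply \eqref{eq:pointwise} by $\lambda$ and take expectations. The second probability in \eqref{eq:two} is then at least the first, minus
\[
2\big(2\sqrt2+\sqrt5\big)\sqrt{\theta/\beta}\le11\sqrt{\theta/\beta}=0.11/w.
\]
This holds for every value of $\Xi$. Averaging over $\Xi$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume \eqref{eq:fast}. In each hybrid, the operation sequence is legal and independent of the random tape. So the selected query errs with probability at most $1/3$. Lemma~\ref{lem:gap} and Claim~\ref{clm:cheap} give
\[
\pi_g\ge0.99-\tfrac13-0.03>0.62,\qquad \pi_0\le0.01+\tfrac13<0.35.
\]
Note that Claim~\ref{clm:cheap} is needed only for the original execution $\cH_g$. Since $g\le w$, Lemma~\ref{lem:step} gives $\pi_0\ge\pi_g-0.11>0.51$, a contradiction.

Hence $t_q\ge\max(1,\kappa^2/300)\ge(\kappa+1)^2/1200$. The theorem follows because $\kappa+1>\log n/(23g\log\beta)$ and $\log\beta=O(\log(t_uw))$.
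\end{proof}

\section{A distance gap for layered graphs}\label{sec:gap}

This section proves Lemma~\ref{lem:gap}. The data structure plays no role in it.

\subsection{Distances double}

Consider any graph of our construction that satisfies \eqref{eq:invariant}, and let $G_j$ be its subgraph induced by $V_0\cup\dots\cup V_j$. Each vertex of $G_j$ belongs to a cluster with a unique ancestor in $Y_j$, where a cluster counts as its own ancestor. Every edge of $G_j$ joins a vertex of a cluster to a vertex of its parent. Hence
\begin{equation}\label{eq:ancestor}
\text{all vertices in a connected component of $G_j$ have the same ancestor in $Y_j$.}
\end{equation}
A \emph{$j$-excursion} is a simple path in $G_j$ whose endpoints are distinct vertices of $V_j$ and whose other vertices lie outside $V_j$.

\begin{lemma}[Doubling]\label{lem:double}
For every $j\in[g]$:
\begin{enumerate}[label=(\alph*)]
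\item every $j$-excursion has length at least $2^j$, and its endpoints conflict;
\item distinct active vertices of $V_j$ are at distance at least $2^{j+1}$ in $G_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
First, (a) implies (b) for the same $j$. A simple path in $G_j$ between distinct vertices of $V_j$ is a concatenation of $j$-excursions. Distinct active vertices do not conflict, so a path between them contains at least two excursions.

We prove (a) by induction on $j$. A $1$-excursion has the form $u,q',u'$ with $q'\in V_0$. It has length $2$, and both endpoints are ports of $q'$.

For $j>1$, write the excursion as $u,v,\dots,v',u'$. The vertices $v,v'$ lie in $V_{j-1}$ and are active. They are distinct, because $u\ne u'$ and an active vertex has only one edge to the next layer. The subpath from $v$ to $v'$ lies in $G_{j-1}$, so by (b) for $j-1$ it has length at least $2^j$. By \eqref{eq:ancestor}, $v$ and $v'$ belong to the same cluster of level $j-1$. Both $u$ and $u'$ are ports of this cluster, so they conflict.
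\end{proof}

\subsection{Proof of the distance gap}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
At the selected query, every edge outside the initial graph comes from a current batch. For any one cluster of level $j\ge1$, the current batches contain at most $D\sum_{i=1}^\kappa\beta^i\le2\Lambda^4$ entries.

\emph{The far case.} In $\cH_g$, the entries of the batches are uniform and independent of $(S,q)$. So the probability that some port of $z_{g-1}$ is active is at most $D\cdot2\Lambda^4/N=2\Lambda^{-8}\le0.01$.

Suppose that no such port is active, and consider a simple path from $q$ to $t$. By \eqref{eq:ancestor} for $G_{g-1}$, its first vertex in $V_g$ is a port of $z_{g-1}$, and is therefore inactive. The vertex just before $t$ is an active vertex of $V_g$. These two vertices are distinct, and the subpath between them lies in $G_g$. It contains a $g$-excursion, so by Lemma~\ref{lem:double}(a) the whole path has length more than $2^g$.

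\emph{The near case.} Consider $\cH_0$, and fix $q$ and all $a_i$ and $r_i$. For $j\in[g]$ let $v_j:=P(z_{j-1},a_{j-1})$, and let $v_{g+1}:=t$. The initial graph contains the edge $qv_1$. By \eqref{eq:plant}, the \emph{planted} entry $(z_j,a_j,r_j)$ of the shifted batch of epoch $e_j$ proposes the edge $v_jv_{j+1}$. If these $g$ edges are all inserted, then $\dist(q,t)\le g+1$.

Given $S$, the shifted batches are independent, and each is uniform subject to \eqref{eq:plant}. So all entries of the current batches other than the planted ones are uniform and independent of $S$. The edge $v_jv_{j+1}$ is refused only if another current entry for the cluster $z_j$ names a vertex that conflicts with $v_j$.

The vertex $v_j$ is a port of $z_{j-1}$. Each other child of $z_j$ has $v_j$ as a port with probability at most $D/N$. So the expected number of vertices that conflict with $v_j$ is at most
\[
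D\,(1+QD/N)\le2\Lambda^{10}.
\]
The edge is therefore refused with probability at most $2\Lambda^4\cdot2\Lambda^{10}/N=4/\Lambda$. A union bound over the levels gives failure probability at most $4g/\Lambda\le0.01$.
\end{proof}

\section*{AI methodology}
The results, proofs and text of this paper were produced by Claude (Anthropic). The proofs have not been checked in a proof assistant.

\appendix
\section{Reductions to other problems}\label{sec:reductions}

For $\alpha\ge2$, let $\mathcal L(\alpha):=\big(\log n/(\log\alpha\cdot\log(t_uw))\big)^2$. We may assume $t_u\le n$, since otherwise $\mathcal L(\alpha)\le1$.

\begin{corollary}
The following bounds hold for data structures with approximation factor $\alpha$ and error probability at most $1/3$ per query.
\begin{enumerate}[label=(\alph*)]
\item An insert-only distance oracle with worst-case update time $t_u$ and expected query time $t_q$ has $t_q=\Omega(\mathcal L(\alpha))$.
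\item A fully dynamic distance oracle for graphs of maximum degree $3$ has $t_q=\Omega(\mathcal L(\alpha\log n))$.
\item Under edge insertions and deletions, $t_u+t_q=\Omega(\mathcal L(\alpha))$ for each of the following values: the distance between two fixed vertices, the cost of a minimum Steiner tree on fixed terminals, the minimum cost of an undirected flow with fixed demands, and the absolute value of the optimum in the min-ratio cycle problem of~\cite{CKL22}.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) We use the standard rollback simulation; see, for example,~\cite{AW14}. Each insertion pushes the addresses and old contents of the cells it writes onto a stack. The writes of a query are discarded when it ends. A deletion of the most recent edge restores the saved contents. Updates then take $O(t_u)$ probes with word size $O(w)$. Every query runs on the memory produced by a fixed insert-only sequence, so its time and error guarantees apply. Theorem~\ref{thm:main} uses no other deletions.

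(b) Replace every vertex $u$ of a $k$-vertex graph by the root of a balanced binary tree with one leaf $u_v$ for each vertex $v$. Represent the edge $uv$ by the edge $u_vv_u$. The new graph has fewer than $2k^2$ vertices and maximum degree $3$. Distances between roots do not decrease, and they grow by a factor of at most $2\lceil\log k\rceil+1$. Apply Theorem~\ref{thm:informal} with $k=\lfloor\sqrt{n/2}\rfloor$ and stretch $O(\alpha\log n)$.

(c) Add an isolated vertex $s$. To answer a query $q\ne t$, insert the edge $sq$, obtain an estimate of $\dist(s,t)=\dist(q,t)+1$, and delete the edge. This estimates $\dist(q,t)$ with stretch $2\alpha$ in amortized time $t_q+2t_u$. The minimum Steiner tree on $\{s,t\}$ and the cheapest unit flow from $s$ to $t$ both have cost $\dist(s,t)$, so the same reduction covers them.

In the min-ratio cycle problem with unit lengths, one minimizes $\langle\mathbf g,\Delta\rangle/\|\Delta\|_1$ over nonzero circulations $\Delta$, for a given gradient vector $\mathbf g$ on the edges. Add a permanent edge $ts$ with gradient $1$, and give all other edges gradient $0$. Add a disjoint triangle so that a nonzero circulation always exists. Every circulation decomposes into cycles that agree with it in direction, so the minimum is attained by a simple cycle. After the edge $sq$ is inserted, the optimum is therefore $-1/(\dist(q,t)+2)$, or $0$ if $q$ and $t$ were disconnected. An $\alpha$-approximation of its absolute value estimates $\dist(q,t)$ with stretch $3\alpha$.
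\end{proof}

\end{document}
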